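\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}

\newtheorem{mydef}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem*{main}{Main Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{corr}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{question}{Question}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\resit}{r\acute{e}sit}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\mK}{\mathfrak{m}_{\K}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\lv}[1]{^{\langle #1 \rangle}}
\renewcommand{\=}{\coloneqq}

\title[Rotation numbers and wildly ramified power series]{Rotation numbers, wildly ramified power series, and the Fargues--Fontaine curve}
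\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a rotation number to every orbit of an analytic automorphism of the disk with wildly ramified reduction, over an ultrametric field of characteristic~$p$.
It extends the multiplier of a cycle, and it takes values in the disk that uniformizes the Fargues--Fontaine curve.
When the reduction is $q$-ramified, the rotation number presents the space of orbit closures as a cover of degree~$q$ of this disk; for $q=1$ it is an isometry.
We deduce that cycles of large period equidistribute on finitely many compact minimal sets, which solves a problem of Lindahl and Rivera-Letelier.
We also show that a nonparabolic cycle is linearizable exactly when the rotation number is constant, and we determine the centralizer of a nonlinearizable germ up to finite index.
\end{abstract}

\maketitle

\section{Introduction}

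Let~$f$ be an analytic automorphism of infinite order of the open unit disk of~$\C_p$, whose iterates~$f^{p^n}$ tend to the identity.
Its dynamics is governed by one analytic function, the \emph{iterative logarithm}
\begin{equation}
  \label{eq:log}
  \lim_{n \to +\infty} \frac{f^{p^n}(z) - z}{p^n},
\end{equation}
see~\cite{Lub94} and~\cite[\S3.2]{Riv03}.
The periodic points are the zeros of this function, so a closed subdisk contains finitely many of them.
Those whose multiplier is not a root of unity are linearizable~\cite{HY83}.

In characteristic~$p$ the limit~\eqref{eq:log} has no meaning, and both conclusions fail.
For~$p$ odd and $0<|\lambda-1|<1$, the polynomial $\lambda z+z^2$ is not linearizable~\cite[Theorem~2.3]{Lin04}, and it has infinitely many cycles on a single sphere~\cite{LRL16a}.
The main tool in this setting has been the sequence of lower ramification numbers.
It yields optimal lower bounds for the norms of periodic points, see~\cite{LRL16a,LRL16b,LN18,NRL20,Nor21}.
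These bounds do not tell how the cycles are arranged inside a sphere, or how the remaining orbits are organized.

In this paper we construct a substitute for~\eqref{eq:log} in characteristic~$p$.
It is a continuous first integral, independent of coordinates, that we call the \emph{rotation number} (Theorem~\ref{thm:rotation} in~\S\ref{ss:rotation}).
For generic reductions it describes the whole space of orbits, as a finite cover of the Fargues--Fontaine disk (Theorem~\ref{thm:uniformization} in~\S\ref{ss:uniformization}).
We apply it to the distribution of periodic points (Theorem~\ref{thm:distribution} in~\S\ref{ss:distribution}), solving~\cite[Problem~1.3]{LRL16a}, and to the linearization problem (Theorem~\ref{thm:linearization} in~\S\ref{ss:linearization}).

Throughout, $p$ is any prime number and $(\K,|\cdot|)$ is a complete, algebraically closed, nontrivially valued field of characteristic~$p$.
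We write~$\cO_{\K}$ for its ring of integers, $\mK$ for the open unit disk, and~$\widetilde{\K}$ for the residue field.

\subsection{The rotation number}
\label{ss:rotation}

\begin{mydef}
A power series~$f$ in~$\cO_{\K}[[z]]$ is \emph{wild} if $|f(0)|<1$ and $|f'(0)-1|<1$.
Equivalently, its reduction~$\widetilde f$ is wildly ramified or is the identity.
\end{mydef}

Every convergent germ $\lambda z+\cdots$ with $|\lambda-1|<1$ becomes wild after a scale change.
A wild power series~$f$ is an isometry of~$\mK$, and its iterates extend to a continuous action $a\mapsto f^a$ of~$\Z_p$, see~\eqref{eq:decay}.
By the \emph{orbit} of a point~$\zeta$ we always mean the compact set
\[ O(\zeta) \= \{ f^a(\zeta) : a \in \Z_p \}. \]
It is either a cycle whose length is a power of~$p$, or an \emph{odometer}: a Cantor set on which~$f$ is conjugate to the map $a\mapsto a+1$ of~$\Z_p$.
The multiplier of a cycle lies in~$1+\mK$, and the cycle is \emph{parabolic} if its multiplier is~$1$.

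Denote by~$\mathrm{d}a$ the Haar probability measure of~$\Z_p$.
The group~$\Z_p^\times$ acts on~$1+\mK$ by exponentiation, and we put
\begin{equation}
  \label{eq:Y}
  \cY \= (1+\mK)/\Z_p^\times
  \quad\text{and}\quad
  d(\lambda,\lambda') \= \exp \int_{\Z_p^\times} \log|\lambda-(\lambda')^a| \dd a,
\end{equation}
using the same letter for an element and for its class.
By the work of Fargues and Fontaine~\cite{FF18}, $(\cY,d)$ is a complete ultrametric space that parametrizes the untilts of~$\K$, see~\S\ref{ss:untilts}.
The quotient of $\cY\setminus\{1\}$ by $\lambda\mapsto\lambda^p$ is the set of closed points of their curve.
We call~$\cY$ the \emph{Fargues--Fontaine disk}.

A series $h=\sum h_jz^j$ in~$\cO_{\K}[[z]]$ is \emph{univalent} if $|h_0|<1$ and $|h_1|=\sup_{j\ge1}|h_j|>0$.

\begin{thm}[Rotation number]
\label{thm:rotation}
For every wild power series~$f$, the maps~$\rho_n$ of Definition~\ref{def:rho} converge uniformly on closed subdisks of~$\mK$ to a continuous map $\rho_f\colon\mK\to\cY$ that only depends on~$f$.
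It has the following properties.
\begin{enumerate}
\item If~$g$ is wild, $h$ is univalent, and $h\circ g=f\circ h$, then $\rho_f\circ h=\rho_g$.
In particular, $\rho_f$ is constant on each orbit.
\item We have $\rho_{f^p}=(\rho_f)^p$.
\item If~$\zeta$ has minimal period~$p^k$ and multiplier~$\lambda$, then $\rho_f(\zeta)=\lambda^{1/p^k}$.
\end{enumerate}
\end{thm}

Roughly speaking, $\rho_n(\zeta)$ is the untilt of~$\K$ over which a lift of~$\zeta$ becomes a point of period~$p^n$ for a lift of~$f$.
The idea of studying a wildly ramified power series through the periodic points of a lift to characteristic zero comes from Wintenberger's work on the field of norms~\cite{Win80}, and from Lubin's proof of Sen's theorem~\cite{Lub95}.

\subsection{Uniformization of the space of orbits}
\label{ss:uniformization}
Recall that the lower ramification numbers of~$\widetilde f$ are $i_n(\widetilde f)\=\mult(\widetilde f^{p^n})-1$, where~$\mult$ denotes the multiplicity of the origin as a fixed point.
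They satisfy $i_{n+1}\ge p\,i_n$, so we can define
\[ e(\widetilde f) \= \Bigl(1-\frac1p\Bigr)\lim_{n\to+\infty}\frac{i_n(\widetilde f)}{p^n}\in(0,+\infty]. \]
Following~\cite{NRL20}, for~$q$ not divisible by~$p$ the series~$\widetilde f$ is \emph{$q$-ramified} if $i_n(\widetilde f)=q(1+p+\cdots+p^n)$ for every~$n$.
In this case $e(\widetilde f)=q$.
For odd~$p$, the number~$e(\widetilde f)$ is finite for a generic series of each given multiplicity~\cite{NRL20,Nor21}.

For~$\zeta$ and~$\zeta'$ in~$\mK$, consider the geometric mean of the distances between their orbits,
\[ \delta(\zeta,\zeta') \= \exp\int_{\Z_p}\log|\zeta-f^a(\zeta')|\dd a. \]
It vanishes precisely when $O(\zeta)=O(\zeta')$, see~\S\ref{ss:size}.
The following is our main result.

\begin{thm}[Uniformization]
\label{thm:uniformization}
Let~$f$ be a wild power series for which $e\=e(\widetilde f)$ is finite.
Then~$e$ is an integer, and for every~$y$ in~$\cY$ there are points $\zeta_1,\ldots,\zeta_e$ in~$\mK$ such that
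\begin{equation}
  \label{eq:product}
  d(\rho_f(\zeta),y)=\prod_{i=1}^e\delta(\zeta,\zeta_i)
  \quad\text{for every $\zeta$ in $\mK$.}
\end{equation}
In particular, $\rho_f$ is surjective and $\rho_f^{-1}(y)=O(\zeta_1)\cup\cdots\cup O(\zeta_e)$.
\end{thm}

Thus~$\rho_f$ behaves like a monic polynomial of degree~$e$ on the space of orbits.
The integrality of~$e$ was known, see~\cite{Sen69,LS98}.
The characterization of $q$-ramified series by Nordqvist and Rivera-Letelier~\cite[Theorem~2]{NRL20}, in terms of {\'E}calle's iterative residue~$\resit$, gives the following explicit case.

\begin{corr}
\label{c:resit}
Suppose~$p$ is odd, and let~$f$ be a wild power series with $q\=\mult(\widetilde f)-1\le p-1$ and $\resit(\widetilde f)\neq0$.
Then~\eqref{eq:product} holds with $e=q$.
If $q=1$, then~$\rho_f$ induces an isometry from the space of orbits, endowed with~$\delta$, onto~$(\cY,d)$.
\end{corr}

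The closest earlier result we know is Wintenberger's theorem~\cite{Win80,Win04}: a wildly ramified series over a perfect field with finite~$e$ comes from a $\Z_p$-extension of a local field of characteristic zero and absolute ramification index~$e$.
That theorem concerns a formal neighborhood of a parabolic point.
Theorem~\ref{thm:uniformization} can be seen as a counterpart on an entire disk, which usually contains infinitely many cycles and no parabolic one.

\subsection{Distribution of periodic points}
\label{ss:distribution}
For~$n\ge1$, the points of minimal period~$p^n$ are zeros of the power series
\[ \Phi_n(f)(z) \= \frac{f^{p^n}(z)-z}{f^{p^{n-1}}(z)-z}. \]
If~$f$ has no parabolic cycle, they are its only zeros, and they are simple.
We call~$r$ in~$|\K^\times|$ \emph{admissible} if $|f(0)|<r<1$.
Then~$f$ preserves the disk $B_r\=\{\zeta\in\K:|\zeta|\le r\}$.

\begin{thm}[Distribution of periodic points]
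\label{thm:distribution}
Let~$f$ be a wild power series such that~$\rho_f$ is not identically~$1$.
This holds if~$f$ has a nonparabolic cycle, and also if~$e(\widetilde f)$ is finite.
Then for each admissible~$r$ there are an integer $e\ge0$ and points $\zeta_1,\ldots,\zeta_e$ in~$B_r$ with the following properties.
\begin{enumerate}
\item We have $\rho_f^{-1}(1)\cap B_r=O(\zeta_1)\cup\cdots\cup O(\zeta_e)$, and each of these orbits is an odometer or a parabolic cycle.
\item There are periodic points~$\zeta_{i,n}$ converging to~$\zeta_i$ as $n\to+\infty$, such that for large~$n$ the zeros of~$\Phi_n(f)$ in~$B_r$, listed with multiplicity, are the points $f^a(\zeta_{i,n})$ with $1\le i\le e$ and $0\le a<p^n$.
\item For every bounded continuous $\phi\colon B_r\to\mathbb{R}$, summing over these zeros we have
\[ \lim_{n\to+\infty}\frac1{p^n}\sum_{\zeta}\phi(\zeta)=\sum_{i=1}^e\int_{\Z_p}\phi(f^a(\zeta_i))\dd a. \]
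\end{enumerate}
If~$e(\widetilde f)$ is finite and~$r$ is close to~$1$, then $e=e(\widetilde f)$ and~$B_r$ contains all the periodic points.
\end{thm}

In particular, the periodic points in~$B_r$ form a relatively compact subset of~$\K$, although~$B_r$ is not compact.
Lindahl and Rivera-Letelier asked whether the measures in the next corollary converge, and suggested regarding them as measures on the Berkovich projective line~\cite[Problem~1.3]{LRL16a}.
They converge already on~$\K$.

\begin{corr}
\label{c:quadratic}
Suppose~$p$ is odd and $0<|\lambda-1|<1$.
Let~$\Pi_n$ be the set of points in~$\mK$ of minimal period~$p^n$ for $\lambda z+z^2$.
Then~$\Pi_n$ converges in the Hausdorff distance to an odometer contained in the sphere of radius $|\lambda-1|^{1-1/p}$ about the origin.
The uniform probability measure on~$\Pi_n$ converges to the invariant probability measure of this odometer.
\end{corr}

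\subsection{Linearization and commuting germs}
\label{ss:linearization}
A cycle is \emph{linearizable} if its first return map is conjugate to its linear part by a convergent power series.

\begin{thm}[Linearization criterion]
\label{thm:linearization}
A nonparabolic cycle of a wild power series~$f$ is linearizable if and only if~$\rho_f$ is constant on~$\mK$.
\end{thm}

This resembles R{\"u}ssmann's theorem on Hamiltonian systems whose frequencies do not vary~\cite{Rus67}.
It shows that linearizability is a property of the whole disk.

\begin{corr}
\label{c:contagion}
Let~$f$ be a wild power series.
If one nonparabolic cycle of~$f$ is linearizable, then all the cycles of~$f$ in~$\mK$ are linearizable, and their multipliers are $\mathbb{Q}_p$-powers of each other.
If~$e(\widetilde f)$ is finite, then no cycle is linearizable.
\end{corr}

According to a conjecture of Herman~\cite[Conjecture~2]{Her87}, in positive characteristic typical indifferent fixed points are not linearizable.
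Lindahl confirmed this for $\lambda z+z^2$ when~$p$ is odd, and for some other polynomials~\cite{Lin04,Lin10}.
Corollary~\ref{c:contagion} applies to every cycle of every series as in Corollary~\ref{c:resit}.

\begin{corr}
\label{c:centralizer}
Let $f(z)=\lambda z+\cdots$ be a convergent germ with $0<|\lambda-1|<1$.
If~$f$ is not linearizable, then $\{f^a:a\in\Z_p\}$ has finite index in the group of invertible convergent germs that fix~$0$ and commute with~$f$.
Hence, two commuting germs whose multipliers are $\Z_p$-independent elements of~$1+\mK$ are simultaneously linearizable.
\end{corr}

For the analogous problem on the circle, see~\cite{Mos90}.

\subsection{Organization}
In~\S\ref{s:iterates} we estimate the iterates of a wild power series.
In~\S\ref{s:approximate} we recall the untilts of~$\K$, define the maps~$\rho_n$, and prove they are equicontinuous.
Theorem~\ref{thm:rotation} is deduced in~\S\ref{s:convergence} from a rigidity property of actions of~$\Z[1/p]$ on a disk.
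We state this property as the Main Lemma, and prove it in~\S\ref{s:main}.
Theorems~\ref{thm:uniformization} and~\ref{thm:distribution} are proved in~\S\ref{s:level}, and Theorem~\ref{thm:linearization} in~\S\ref{s:linearization}.
We close with examples in~\S\ref{s:examples}.

\section{Iterates of wild power series}
\label{s:iterates}
This section collects what we need about the size and the zeros of $f^{p^n}(z)-z$.

Let~$C$ be a complete and algebraically closed ultrametric field.
Radii of disks are always in~$|C^\times|$.
We write~$B(\zeta,s)$ for a closed disk, $\|\cdot\|_B$ for the supremum norm on a closed disk~$B$, and $\|\cdot\|_r\=\|\cdot\|_{B(0,r)}$.
These norms are multiplicative.
Let $r<1$, and let $\phi\neq0$ in~$\cO_C[[z]]$ have zeros $w_1,\ldots,w_N$ in~$B(0,r)$, listed with multiplicity.
By Weierstrass preparation, for $B(\zeta,s)\subseteq B(0,r)$ we have
\begin{equation}
  \label{eq:jensen}
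  \|\phi\|_r\le r^N
  \quad\text{and}\quad
  \|\phi\|_{B(\zeta,s)}=\|\phi\|_r\prod_{j=1}^N\frac{\max\{s,|\zeta-w_j|\}}{r}.
\end{equation}
For a power series~$h$, put $h[z,z']\=(h(z)-h(z'))/(z-z')$.
Then
\begin{equation}
  \label{eq:Phi}
  \Phi_1(h)(z)=\sum_{j=0}^{p-1}h^j[z,h(z)]
  \quad\text{and}\quad
  \Phi_n(h)=\Phi_1(h^{p^{n-1}}).
\end{equation}
These formulas involve no division, and we take them as the definition of~$\Phi_n$ over any ring where the substitutions converge.

\subsection{The size of the iterates}
\label{ss:size}
Fix a wild power series~$f$ and put $\Delta_n(z)\=f^{p^n}(z)-z$.
Let $B\subset\mK$ be a closed disk of radius~$s$ with $\|\Delta_n\|_B\le s$.
On analytic functions on~$B$, the operator $U\phi\=\phi\circ f^{p^n}-\phi$ has norm at most $\|\Delta_n\|_B/s$.
In characteristic~$p$ we have $U^p\phi=\phi\circ f^{p^{n+1}}-\phi$, as in~\cite[\emph{Exemple}~3.19]{Riv03}.
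Therefore
\begin{equation}
  \label{eq:monotone}
  \|\Delta_{n+1}\|_B/s\le(\|\Delta_n\|_B/s)^p.
\end{equation}
For an admissible~$r$, choose $\theta=\theta(r)$ in~$(0,1)$ with $\|\Delta_0\|_r\le\theta r$.
Then
\begin{equation}
  \label{eq:decay}
  \|\Delta_n\|_r\le r\theta^{p^n}
  \quad\text{and}\quad
  \|\Phi_n(f)\|_r\le(\|\Delta_{n-1}\|_r/r)^{p-1}\le\theta^{p^n-p^{n-1}}.
\end{equation}
So the power series~$f^a$ is defined for every~$a$ in~$\Z_p$, and $|f^a(\zeta)-\zeta|\le\theta^{p^j}$ for~$\zeta$ in~$B_r$ and~$a$ in~$p^j\Z_p$.
Integrating, we obtain $\delta(\zeta,\zeta')=0$ when~$\zeta$ is in~$O(\zeta')$.
Otherwise $\delta(\zeta,\zeta')\ge\dist(\zeta,O(\zeta'))>0$.

By~\eqref{eq:monotone} and~\eqref{eq:decay}, for every closed disk $B\subset\mK$ the limit
\[ \varepsilon(B)\=\lim_{n\to+\infty}\|\Delta_n\|_B^{1/p^n} \]
exists and is less than~$1$.
We say~$f$ is \emph{ordinary} if $\varepsilon(B)>0$ for some~$B$.

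\begin{prop}
\label{p:uniform}
Suppose~$f$ is ordinary, $r$ is admissible, and $s\le r$.
Then $\varepsilon(B(\zeta,s))$ is bounded away from~$0$ and~$1$ for~$\zeta$ in~$B_r$, and the convergence of $\|\Delta_n\|_{B(\zeta,s)}^{1/p^n}$ is uniform for~$\zeta$ in~$B_r$.
\end{prop}

\begin{proof}
We use the classical energy argument for monotone sequences of potentials.
Enlarging~$r$, assume $\varepsilon(B_r)>0$.
Let~$\mu_n$ be~$p^{-n}$ times the counting measure of the zeros of~$\Delta_n$ in~$B_r$, with multiplicity.
By~\eqref{eq:jensen}, the masses of these measures are bounded by a constant~$M$.
Consider the kernel
\[ k(\zeta,w)\=\log\frac{r}{\max\{s,|\zeta-w|\}}=\int_s^r\mathbf{1}_{\{|\zeta-w|\le t\}}\frac{\mathrm{d}t}{t}. \]
It is positive semidefinite, because $|\zeta-w|\le t$ is an equivalence relation.
Denote by $\langle\cdot,\cdot\rangle$ the resulting form on finitely supported measures, and by~$\|\cdot\|$ its seminorm.
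By~\eqref{eq:jensen},
\begin{equation}
  \label{eq:potential}
  p^{-n}\log\bigl(\|\Delta_n\|_{B(\zeta,s)}/s\bigr)=c_n-u_n(\zeta),
\end{equation}
where $c_n\=p^{-n}\log(\|\Delta_n\|_r/s)$ converges and $u_n(\zeta)\=\int k(\zeta,w)\dd\mu_n(w)$ lies in $[0,M\log(r/s)]$.
Together with~\eqref{eq:decay}, this gives the first assertion.

As soon as $r\theta^{p^n}\le s$, the left side of~\eqref{eq:potential} is nonincreasing in~$n$, by~\eqref{eq:monotone}.
So there are $\eta_n\to0$ such that $u_m\ge u_n-\eta_n$ for large~$n$ and all $m\ge n$.
Integrating against~$\mu_n$ gives $\langle\mu_m,\mu_n\rangle\ge\|\mu_n\|^2-M\eta_n$, hence
\[ 0\le\|\mu_m-\mu_n\|^2\le\|\mu_m\|^2-\|\mu_n\|^2+2M\eta_n. \]
It follows first that the bounded sequence~$\|\mu_n\|$ converges, and then that~$(\mu_n)$ is Cauchy.
By the Cauchy--Schwarz inequality, $|u_m-u_n|\le\sqrt{\log(r/s)}\,\|\mu_m-\mu_n\|$ on~$B_r$.
\end{proof}

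\subsection{Formal cycles}
Let~$C$ have residue characteristic~$p$, and let~$g$ in~$\cO_C[[z]]$ satisfy $|g(0)|<1$ and $|g'(0)-1|<1$.
If $g^{p^n}(w)=w$, then the \emph{formal cycle of length~$p^n$ through~$w$} is the list $w,g(w),\ldots,g^{p^n-1}(w)$, possibly with repetitions.

\begin{lemma}
\label{l:cycles}
If $\Phi_n(g)\neq0$, then its zeros in the open unit disk, listed with multiplicity, split into formal cycles of length~$p^n$.
\end{lemma}

\begin{proof}
The zeros are fixed by~$g^{p^n}$, and their multiplicities are constant along cycles.
Let~$w$ have minimal period~$p^{n-m}$ with $m\ge1$, and let~$h$ be the germ of~$g^{p^{n-m}}$ at~$w$.
We must show that~$p^m$ divides $\mult(h^{p^m})-\mult(h^{p^{m-1}})$.
In characteristic~$p$, both terms equal~$1$ if $h'(w)\neq1$, and if $h'(w)=1$ the assertion is Sen's theorem~\cite[Theorem~1]{Sen69}.
In characteristic zero, the two terms are equal unless~$h'(w)$ is a root of unity of order exactly~$p^m$.
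In that case the second term is~$1$, and the first is congruent to~$1$ modulo~$p^m$ because~$h^{p^m}$ commutes with~$h$.
\end{proof}

\section{Approximate rotation numbers}
\label{s:approximate}
Here we define the maps~$\rho_n$ and bound their modulus of continuity.

\subsection{Untilts}
\label{ss:untilts}
Let $A\=W(\cO_{\K})$ be the ring of Witt vectors, with Teichm{\"u}ller map~$[\cdot]$ and Frobenius automorphism~$\varphi$.
It is complete for the $\langle p,[\varpi]\rangle$-adic topology, where $0<|\varpi|<1$.
An element $\sum_{j\ge0}[a_j]p^j$ is \emph{primitive} if $|a_0|<1$ and $|a_1|=1$.
We use the following facts.

\begin{prop}[\cite{FF18}, \S\S2.2--2.3]
\label{p:FF}
The map
\[ \lambda\mapsto\bigl\langle1+[\lambda^{1/p}]+\cdots+[\lambda^{1/p}]^{p-1}\bigr\rangle \]
identifies~$\cY$ with the set of ideals of~$A$ generated by a primitive element.
For~$y$ in~$\cY$, denote by~$b(y)$ the image of~$b\in A$ in $\cO_y\=A/y$.
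Then the following properties hold.
\begin{enumerate}
\item The ring~$\cO_y$ is the ring of integers of a complete and algebraically closed field~$(C_y,|\cdot|_y)$.
It has characteristic zero, except that $C_1=\K$.
\item The map $a\mapsto a^\sharp\=[a](y)$ from~$\cO_{\K}$ to~$\cO_y$ is surjective, multiplicative, norm preserving, and additive modulo~$p$.
\item The function $(y,y')\mapsto|\xi(y')|_{y'}$, where~$\xi$ generates~$y$, is a complete ultrametric on~$\cY$.
\end{enumerate}
\end{prop}

The field~$C_y$ is called an \emph{untilt} of~$\K$.
When~$y$ is understood, we write
\[ \zeta\lv{n}\=(\zeta^{1/p^n})^\sharp. \]
The metric in~(3) is the one defined in~\eqref{eq:Y}.
Indeed, take $y=\lambda$ and $y'=\lambda'$ distinct, and factor the cyclotomic polynomial of order~$p^n$ in~$C_{y'}$.
This gives $\xi(y')=\prod_a(\lambda\lv n-((\lambda')^a)\lv n)$, with~$a$ running over $(\Z/p^n\Z)^\times$.
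For large~$n$ the factors have norm $|\lambda-(\lambda')^a|^{1/p^n}$, by~(2).
Note also that $d(y,1)=|p|_y$, and that~$\varphi$ acts on~$\cY$ as the homeomorphism $\lambda\mapsto\lambda^p$.

\subsection{Lifts and their periodic points}
By a \emph{lift} of a wild power series~$f$ we mean a series~$F$ in~$A[[z]]$ that reduces to~$f$ modulo~$p$, and whose image in~$W(\widetilde{\K})[[z]]$ is congruent to~$z$ modulo~$z^2$.
Applying~$[\cdot]$ to the coefficients of~$f$ gives the \emph{Teichm{\"u}ller lift}.
Since~$F(0)$ is topologically nilpotent, a lift can be iterated.
For~$\zeta$ in~$\mK$, formula~\eqref{eq:Phi} shows that $\Phi_n(F)([\zeta])$ has image~$p$ in~$W(\widetilde{\K})$.
It is therefore primitive.

\begin{mydef}
\label{def:rho}
For a lift~$F$ of~$f$, an integer $n\ge1$, and~$\zeta$ in~$\mK$, put
\[ \rho_n(\zeta)=\rho_n^F(\zeta)\=\bigl\langle\varphi^{-n}\bigl(\Phi_n(F)([\zeta])\bigr)\bigr\rangle\in\cY. \]
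\end{mydef}

For~$y$ in~$\cY$, let~$F_{n,y}$ in~$\cO_y[[z]]$ be obtained by applying $b\mapsto\varphi^{-n}(b)(y)$ to the coefficients of~$F$.
By Proposition~\ref{p:FF}(3),
\begin{equation}
  \label{eq:distance}
  d(\rho_n(\zeta),y)=\bigl|\Phi_n(F_{n,y})(\zeta\lv n)\bigr|_y,
  \quad\text{and so}\quad
  d(\rho_n(\zeta),1)=|\Phi_n(f)(\zeta)|^{1/p^n}.
\end{equation}
Modulo~$p$, the map $\zeta\mapsto\zeta\lv n$ is a ring homomorphism that takes~$f$ to~$F_{n,y}$.
Hence, for all~$\zeta$ and~$\zeta'$ in~$\mK$ and every integer~$a$,
\begin{equation}
  \label{eq:transfer}
  \max\bigl\{|F_{n,y}^a(\zeta\lv n)-(\zeta')\lv n|_y,|p|_y\bigr\}
  =\max\bigl\{|f^a(\zeta)-\zeta'|^{1/p^n},|p|_y\bigr\}.
\end{equation}

\begin{prop}
\label{p:equicontinuity}
Let~$r$ be admissible, let $\theta=\theta(r)$, and let $n\ge m\ge1$.
Then for all~$\zeta$ and~$\zeta'$ in~$B_r$ with $|\zeta-\zeta'|\le\theta^{p^m}$, we have
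\[ d(\rho_n(\zeta),1)\le\theta^{1-1/p}
\quad\text{and}\quad
d(\rho_n(\zeta),\rho_n(\zeta'))\le\theta^{m(1-1/p)}. \]
\end{prop}

\begin{proof}
The first inequality follows from~\eqref{eq:decay} and~\eqref{eq:distance}.
Put $y\=\rho_n(\zeta)$, so that $|p|_y\le\theta^{1/p}$ and~$\zeta\lv n$ is a zero of~$\Phi_n(F_{n,y})$.
By Lemma~\ref{l:cycles}, this series is divisible in~$\cO_y[[z]]$ by the monic polynomial whose roots are the formal cycle through~$\zeta\lv n$.
Thus
\[ d(\rho_n(\zeta'),y)\le\prod_{a=0}^{p^n-1}\bigl|(\zeta')\lv n-F_{n,y}^a(\zeta\lv n)\bigr|_y. \]
For $0\le j<m$, there are $p^{n-j}(1-1/p)$ indices~$a$ of $p$-adic valuation~$j$.
For each of them $|f^a(\zeta)-\zeta'|\le\theta^{p^j}$, so by~\eqref{eq:transfer} the corresponding factor is at most~$\theta^{p^{j-n}}$.
The remaining factors are at most~$1$.
\end{proof}

\section{Existence of the rotation number}
\label{s:convergence}
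To prove Theorem~\ref{thm:rotation}, we follow the iterates of~$F_{n,y}$ of order comparable to~$p^n$ near a point, and let~$n$ tend to infinity.
The limit is an object of the following kind.

\begin{mydef}
Let~$C$ be a complete and algebraically closed ultrametric field of residue characteristic~$p$.
A \emph{regular action} over~$C$ is a family $(T_a)_{a\in\Z[1/p]}$ of series in~$\cO_C[[z]]$ with
\[ |T_a(0)|<1,\quad T_0(z)=z,\quad\text{and}\quad T_{a+b}=T_a\circ T_b, \]
for which there is~$\varepsilon$ in~$(0,1)$ such that $|T_{p^{-j}}(0)|=\varepsilon^{p^{-j}}$ for every large integer~$j$.
\end{mydef}

The next result, proved in~\S\ref{s:main}, turns a congruence between regular actions into an exact equality.

\begin{main}
Let~$(T_a)$ and~$(S_a)$ be regular actions over~$C$.
Let~$\psi$ in~$z\cO_C[[z]]$ have Weierstrass degree~$p^k$, and suppose that $\psi\circ S_a\equiv T_a\circ\psi\pmod p$ for every~$a$.
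Then
\[ |\Phi_1(T_{1/p})(0)|=|\Phi_1(S_{p^{k-1}})(0)|. \]
\end{main}

Both the convergence and the invariance of the rotation number come from the following consequence.

\begin{prop}
\label{p:comparison}
Let~$f$ and~$g$ be wild power series with lifts~$F$ and~$G$, and let~$h$ be univalent with $h\circ g=f\circ h$.
Then for~$k$ in~$\{0,1\}$,
\[ d\bigl(\rho_n^F(h(\zeta)),\rho_{n+k}^G(\zeta)\bigr)\to0\quad\text{as $n\to+\infty$,} \]
uniformly on closed subdisks of~$\mK$.
\end{prop}

\begin{proof}
The map~$h$ multiplies distances by~$|h'(0)|$, so
\begin{equation}
  \label{eq:similar}
  |f^{p^m}(h(\zeta))-h(\zeta)|=|h'(0)|\cdot|g^{p^m}(\zeta)-\zeta|.
\end{equation}
By Proposition~\ref{p:uniform}, $f$ is ordinary if and only if~$g$ is.
If they are not, both sequences of maps converge to~$1$ uniformly on closed subdisks, by~\eqref{eq:decay} and~\eqref{eq:distance}.
So assume they are ordinary.

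Suppose the assertion fails.
Then there are $\eta>0$, an admissible~$r$ for~$g$, and points~$\zeta_n$ in~$B_r$ for~$n$ in an infinite set~$\mathcal N$, such that
\begin{equation}
  \label{eq:contrary}
  d\bigl(\rho_n^F(h(\zeta_n)),\rho_{n+k}^G(\zeta_n)\bigr)>\eta.
\end{equation}
By Proposition~\ref{p:equicontinuity} there is $s\le r$ such that, for large~$n$, this inequality persists when~$\zeta_n$ moves inside~$B(\zeta_n,s)$.
An analytic function on this disk attains its supremum norm outside finitely many open subdisks of radius~$s$.
So we can assume that
\[ |g^{p^m}(\zeta_n)-\zeta_n|=\|g^{p^m}(z)-z\|_{B(\zeta_n,s)}\quad\text{for every $m\le n$.} \]
From now on, limits are taken along a nonprincipal ultrafilter on~$\mathcal N$.
By Proposition~\ref{p:uniform} and~\eqref{eq:similar}, there is~$\varepsilon$ in~$(0,1)$ such that for every $j\ge0$
\begin{equation}
  \label{eq:scale}
  \lim|g^{p^{n-j}}(\zeta_n)-\zeta_n|^{1/p^n}
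  =\lim|f^{p^{n-j}}(h(\zeta_n))-h(\zeta_n)|^{1/p^n}
  =\varepsilon^{p^{-j}}.
\end{equation}

Put $y_n\=\rho_n^F(h(\zeta_n))$.
Let~$C$ be the ring of bounded sequences in $\prod_nC_{y_n}$, modulo those whose norms tend to~$0$.
With the limit norm, it is a complete and algebraically closed field.
By the first inequality in Proposition~\ref{p:equicontinuity} we have $|p|<1$ in~$C$.
In~$C_{y_n}$, put $w_n\=h(\zeta_n)\lv n$ and $x_n\=\zeta_n\lv{n+k}$.
For~$a$ in~$\Z[1/p]$ the number~$ap^n$ is an integer for large~$n$, so the sequences
\[ F_{n,y_n}^{ap^n}(w_n+z)-w_n
\quad\text{and}\quad
G_{n+k,y_n}^{ap^n}(x_n+z)-x_n \]
define, coefficient by coefficient, series~$T_a$ and~$S_a$ in~$\cO_C[[z]]$.
By~\eqref{eq:transfer} and~\eqref{eq:scale}, for large~$j$ we have
\[ |T_{p^{-j}}(0)|=\varepsilon^{p^{-j}}
\quad\text{and}\quad
|S_{p^{-j}}(0)|=\varepsilon^{p^{-j-k}}. \]
The maps involved are isometries, so $|T_a(0)|<1$ and $|S_a(0)|<1$ for every~$a$.
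It follows that compositions, as well as formula~\eqref{eq:Phi}, pass to the limit.
Hence~$(T_a)$ and~$(S_a)$ are regular actions.

Let~$H_n$ be obtained by applying $b\mapsto b\lv n$ to the coefficients of~$h$, and put $\psi_n(z)\=H_n(z^{p^k})$.
Modulo~$p$ we have
\[ \psi_n\circ G_{n+k,y_n}\equiv F_{n,y_n}\circ\psi_n
\quad\text{and}\quad
\psi_n(x_n)\equiv w_n, \]
and $\psi_n(x_n+z)-\psi_n(x_n)$ is congruent to a series in~$z^{p^k}$ whose first coefficient is~$h'(\zeta_n)\lv n$.
The norm $|h'(0)|^{1/p^n}$ of this coefficient tends to~$1$.
So the series~$\psi$ defined by the sequence $\psi_n(x_n+z)-\psi_n(x_n)$ satisfies the hypotheses of the Main Lemma.
However, \eqref{eq:distance} and~\eqref{eq:contrary} give
\[ |\Phi_1(T_{1/p})(0)|=\lim d\bigl(\rho_n^F(h(\zeta_n)),y_n\bigr)=0 \]
and
\[ |\Phi_1(S_{p^{k-1}})(0)|=\lim d\bigl(\rho_{n+k}^G(\zeta_n),y_n\bigr)\ge\eta. \]
This contradicts the Main Lemma.
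\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rotation}]
Apply Proposition~\ref{p:comparison} with $G=F$, $h(z)=z$, and $k=1$.
Since~$\cY$ is complete and ultrametric, the maps~$\rho_n^F$ converge uniformly on closed subdisks.
The limit is continuous by Proposition~\ref{p:equicontinuity}.
The case $k=0$ shows that it does not depend on the lift, and gives~(1).

The series~$F^p$ is a lift of~$f^p$, and $\Phi_n(F^p)=\Phi_{n+1}(F)$.
So $\rho_n^{F^p}=\varphi\circ\rho_{n+1}^F$, which gives~(2).
By~(1) and~(2), it is enough to prove~(3) when $\zeta=0$ and $k=0$.
For the Teichm{\"u}ller lift we then have $\Phi_n(F)(0)=\sum_{j=0}^{p-1}[\lambda]^{jp^{n-1}}$, so $\rho_n(0)=\lambda$ for every~$n$.
\end{proof}

For later use, note that~\eqref{eq:decay} and~\eqref{eq:distance} give, for every admissible~$r$,
\begin{equation}
  \label{eq:height}
  \sup_{\zeta\in B_r}d(\rho_f(\zeta),1)=\lim_{n\to+\infty}\|\Phi_n(f)\|_r^{1/p^n}=\varepsilon(B_r)^{1-1/p}.
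\end{equation}

\section{Proof of the Main Lemma}
\label{s:main}
We show that a regular action consists of translations in the formal multiplicative group.
Fix a regular action~$(T_a)$ over~$C$, and put $v_a\=T_a(0)$.
The point is that the law $(v_a,v_b)\mapsto v_{a+b}$ extends analytically in each variable separately, and that the set of the~$v_a$ is large enough to force joint analyticity.
Interpolation is a classical tool for such statements, see~\cite{Sic69}.

\begin{prop}
\label{p:group}
The following properties hold.
\begin{enumerate}
\item For every~$\phi$ in~$\cO_C[[z]]$, the supremum of the norms of the coefficients of~$\phi$ is equal to $\sup_a|\phi(v_a)|$.
\item There is~$\Theta$ in $1+z\cO_C[[z]]^\times$ such that $\Theta\circ T_a=\Theta(v_a)\cdot\Theta$ for every~$a$.
\end{enumerate}
\end{prop}

\begin{proof}
Each~$T_a$ is an isometry of the open unit disk.
Hence $|v_a-v_b|=|v_{a-b}|$ and $|v_{a+b}|\le\max\{|v_a|,|v_b|\}$.
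Put $t_j\=\varepsilon^{p^{-j}}$, and fix~$m$ such that $|v_{p^{-j}}|=t_j$ for all $j\ge m$.
If~$a$ has exact denominator~$p^j$ with $j>m$, then~$a$ and~$p^{1-j}$ generate~$p^{-j}\Z$.
Since $t_{j-1}<t_j$, this forces $|v_a|=t_j$.

For $j>m$, let~$I_j$ be a set of representatives of $p^{-j}\Z/p^{-m}\Z$ containing~$0$.
For~$a$ in~$I_j$, put
\[ P_j(z)\=\prod_{b\in I_j}(z-v_b)
\quad\text{and}\quad
L_{j,a}(z)\=\prod_{b\in I_j\setminus\{a\}}\frac{z-v_b}{v_a-v_b}. \]
For $m<l\le j$, there are $p^{l-m}(1-1/p)$ elements~$b$ of~$I_j$ with $|v_b|=t_l$.
Moreover, the denominator of~$L_{j,a}$ has norm $\prod_{b\neq0}|v_b|$ for every~$a$.
Therefore
\begin{equation}
  \label{eq:lagrange}
  \|P_j\|_{t_m}\le t_m^{(j-m)(1-1/p)}
  \quad\text{and}\quad
  \|L_{j,a}\|_{t_m}\le1.
\end{equation}
By Weierstrass division by~$P_j$, every~$\phi$ in~$\cO_C[[z]]$ satisfies
\begin{equation}
  \label{eq:interpolation}
  \Bigl\|\phi-\sum_{a\in I_j}\phi(v_a)L_{j,a}\Bigr\|_{t_m}\le\|P_j\|_{t_m}.
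\end{equation}
Letting $j\to+\infty$ gives $\|\phi\|_{t_m}\le\sup_a|\phi(v_a)|$.
Letting $m\to+\infty$ gives~(1).

To prove~(2), put
\[ \Gamma_j(z,w)\=\sum_{a\in I_j}L_{j,a}(z)T_a(w). \]
For $|z|\le t_m$, this is a series in~$w$ with integer coefficients.
Since $T_a(v_b)=T_b(v_a)$, inequality~\eqref{eq:interpolation} applied to~$T_b$ reads
\[ |\Gamma_j(z,v_b)-T_b(z)|\le\|P_j\|_{t_m}
\quad\text{for every~$b$ in $\Z[1/p]$.} \]
By~(1) in the variable~$w$ and by~\eqref{eq:lagrange}, each coefficient of~$\Gamma_j(z,\cdot)$ converges uniformly for $|z|\le t_m$ as $j\to+\infty$.
The limit~$\Gamma$ satisfies
\[ \Gamma(z,v_b)=T_b(z)\quad\text{for every $b$,} \]
so by~(1) it does not depend on~$m$.
Its coefficients are thus analytic and bounded by~$1$ on the open unit disk.
That is, $\Gamma$ is in~$\cO_C[[z,w]]$.
We have $\Gamma(v_a,v_b)=v_{a+b}$ and $v_0=0$.
Applying~(1) in each variable, we conclude that~$\Gamma$ is a commutative formal group law.

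Multiplication by~$p$ in this group maps~$v_{p^{-j-1}}$ to~$v_{p^{-j}}$.
So it satisfies $|[p]_\Gamma(v)|=|v|^p$ at points~$v$ of norm arbitrarily close to~$1$.
This is only possible if its Weierstrass degree is~$p$, so~$\Gamma$ has height one.
A formal group of height one over~$\cO_C$ is isomorphic to the formal multiplicative group: the Cartier duals of its torsion subgroups are {\'e}tale, hence constant, because~$\cO_C$ is strictly Henselian.
Any such isomorphism~$\Theta$ satisfies~(2).
\end{proof}

\begin{proof}[Proof of the Main Lemma]
Let~$\Theta_T$ and~$\Theta_S$ be given by Proposition~\ref{p:group}(2).
They conjugate~$T_a$ and~$S_a$ to the multiplications by elements~$\alpha_a$ and~$\beta_a$ of~$1+\mathfrak m_C$, respectively.
The series $\Psi\=\Theta_T\circ\psi\circ\Theta_S^{-1}$ in~$\cO_C[[x-1]]$ satisfies
\[ \Psi(1)=1
\quad\text{and}\quad
\Psi(\beta_ax)\equiv\alpha_a\Psi(x)\pmod p. \]
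In particular $\Psi(\beta_a)\equiv\alpha_a$.
So the congruence $\Psi(xx')\equiv\Psi(x)\Psi(x')$ holds whenever $x'=\beta_a$, and by Proposition~\ref{p:group}(1) it holds identically.
The endomorphisms of the formal multiplicative group over the local ring~$\cO_C/p\cO_C$ are the maps $x\mapsto x^c$ with~$c$ in~$\Z_p$.
In view of the Weierstrass degree of~$\psi$, we get $\Psi(x)\equiv x^{p^kc}$ with~$c$ in~$\Z_p^\times$.

Thus $a\mapsto\alpha_a\beta_a^{-p^kc}$ is a homomorphism from~$\Z[1/p]$ to $1+p\cO_C$.
The only infinitely $p$-divisible element of this last group is~$1$.
Therefore $\alpha_{1/p}=(\beta_{p^{k-1}})^c$.
Finally, we have
\[ |\Phi_1(T_a)(0)|=
\begin{cases}
|\alpha_a^p-1|/|\alpha_a-1| & \text{if $\alpha_a\neq1$;}\\
|p| & \text{if $\alpha_a=1$,}
\end{cases} \]
and similarly for~$S_a$.
The right side does not change when~$\alpha_a$ is raised to a power in~$\Z_p^\times$, and the Main Lemma follows.
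\end{proof}

\section{Level sets of the rotation number}
\label{s:level}
Theorems~\ref{thm:uniformization} and~\ref{thm:distribution} both follow from a local form of~\eqref{eq:product}, valid for every wild power series~$f$.
Fix a lift~$F$, write $\rho\=\rho_f$, and for $s>0$ put
\[ \delta_s(\zeta,\zeta')\=\exp\int_{\Z_p}\log\max\{s,|\zeta-f^a(\zeta')|\}\dd a. \]

\begin{prop}
\label{p:level}
Let~$r$ be admissible and let~$y$ in~$\cY$ be such that $M\=\sup_{B_r}d(\rho,y)$ is positive.
Then there are an integer $e\ge0$ with $r^e\ge M$, and points $\zeta_1,\ldots,\zeta_e$ in~$B_r$, such that for every~$\zeta$ in~$B_r$ and every $s\le r$
\begin{equation}
  \label{eq:local}
  \sup_{B(\zeta,s)}d(\rho,y)=\frac M{r^e}\prod_{i=1}^e\delta_s(\zeta,\zeta_i)
  \quad\text{and}\quad
  d(\rho(\zeta),y)=\frac M{r^e}\prod_{i=1}^e\delta(\zeta,\zeta_i).
\end{equation}
Moreover, for large~$n$ the zeros of~$\Phi_n(F_{n,y})$ in~$B(0,r^{1/p^n})$ are the~$e$ formal cycles through points $\zeta_{1,n}\lv n,\ldots,\zeta_{e,n}\lv n$, where $\dist(\zeta_{i,n},O(\zeta_i))\to0$.
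\end{prop}

\begin{proof}
Put $\phi_n\=\Phi_n(F_{n,y})$ and $r_n\=r^{1/p^n}$.
If $s^{1/p^n}\ge|p|_y$, then by~\eqref{eq:transfer} and Proposition~\ref{p:FF}(2) the map $\zeta'\mapsto(\zeta')\lv n$ sends~$B(\zeta,s)$ onto~$B(\zeta\lv n,s^{1/p^n})$.
So by~\eqref{eq:distance} the norms $M_n\=\|\phi_n\|_{r_n}$ tend to~$M$.
For large~$n$ the disk~$B(0,r_n)$ is invariant under~$F_{n,y}$.
By Lemma~\ref{l:cycles}, the zeros of~$\phi_n$ in it form a certain number~$e_n$ of formal cycles, through points~$\zeta_{i,n}\lv n$ with~$\zeta_{i,n}$ in~$B_r$.
By~\eqref{eq:jensen} we have $r^{e_n}\ge M_n$, so~$e_n$ is bounded by an integer~$E$.

Fix $s_0\le r/2$, and let~$n$ be so large that $s_0^{1/p^n}\ge|p|_y$ and $\|\Delta_n\|_r\le s_0$.
For $s\ge s_0$, the integrand defining $\delta_s(\zeta,\zeta_{i,n})$ only depends on~$a$ modulo~$p^n$.
Hence~\eqref{eq:jensen}, \eqref{eq:distance}, and~\eqref{eq:transfer} give
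\begin{equation}
  \label{eq:finite}
  \sup_{B(\zeta,s)}d(\rho_n,y)=\frac{M_n}{r^{e_n}}\prod_{i=1}^{e_n}\delta_s(\zeta,\zeta_{i,n})
  \quad\text{for $\zeta\in B_r$ and $s_0\le s\le r$.}
\end{equation}
The left side converges uniformly in~$(\zeta,s)$, and the right side is at least $M_n(s_0/r)^E$.
So the logarithm of the right side converges uniformly.

The orbits in~$B_r$ form a complete ultrametric space~$X$ for the distance~$\dist$, which agrees on them with the Hausdorff distance.
We show that the unordered lists $(O(\zeta_{i,n}))_i$ form a Cauchy sequence.
Let~$k_n(\zeta,t)$ be the number of indices~$i$ with $\dist(\zeta,O(\zeta_{i,n}))\le t$.
Let~$\nu(\zeta,t)$ be the Haar measure of $\{a:|f^a(\zeta)-\zeta|\le t\}$.
By~\eqref{eq:decay}, for $t\ge s_0$ it is bounded below by a constant $\nu_0>0$ independent of~$\zeta$.
For $s<s'$ we have
\[ \sum_{i=1}^{e_n}\log\frac{\delta_{s'}(\zeta,\zeta_{i,n})}{\delta_s(\zeta,\zeta_{i,n})}
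=\int_s^{s'}k_n(\zeta,t)\nu(\zeta,t)\frac{\mathrm{d}t}t. \]
Therefore, if~$n$ and~$n'$ are large, for every~$\zeta$ in~$B_r$ and every interval $J\subseteq[s_0,2s_0]$
\[ \Bigl|\int_J\bigl(k_n(\zeta,t)-k_{n'}(\zeta,t)\bigr)\nu(\zeta,t)\frac{\mathrm{d}t}t\Bigr|<\frac{\nu_0\log2}{2E+1}. \]
The integer valued function $k_n(\zeta,\cdot)-k_{n'}(\zeta,\cdot)$ has at most~$2E$ jumps.
So it is constant on an interval~$J$ of logarithmic length $(\log2)/(2E+1)$, and there it must vanish.
In other words, each point of~$X$ is the center of a ball of radius at most~$2s_0$ that contains equally many terms of the two lists.
Take these balls for the finitely many terms of both lists, and keep the maximal ones.
They are disjoint, so $e_n=e_{n'}$ and the two lists can be matched within distance~$2s_0$.

Since~$s_0$ is arbitrary, $e_n$ is eventually equal to an integer~$e$, and after reordering~$O(\zeta_{i,n})$ converges to an orbit~$O(\zeta_i)$.
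For fixed~$s$ and large~$n$ we have $\delta_s(\cdot,\zeta_{i,n})=\delta_s(\cdot,\zeta_i)$.
So~\eqref{eq:finite} gives the first formula in~\eqref{eq:local}.
The second follows by letting $s\to0$, using the continuity of~$\rho$ and monotone convergence.
\end{proof}

By~\eqref{eq:local}, a level set of a nonconstant~$\rho$ meets each~$B_r$ in finitely many orbits, hence in a compact set.
In particular,
\begin{equation}
  \label{eq:identity}
  \text{if~$\rho$ is constant on some disk, then it is constant on~$\mK$.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:uniformization}]
Write $i_n\=i_n(\widetilde f)$ and $M(r)\=\sup_{B_r}d(\rho,1)$.
We have $\|\Delta_n\|_r\ge r^{i_n+1}$, with equality when~$r$ is close enough to~$1$, depending on~$n$.
By~\eqref{eq:monotone} and~\eqref{eq:height}, we obtain $M(r)\ge r^e$ for every admissible~$r$, and $M(r)\le r^{(1-1/p)i_n/p^n}$ for~$r$ close to~$1$.
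Hence
\begin{equation}
  \label{eq:slope}
  \lim_{r\to1}\frac{\log M(r)}{\log r}=e.
\end{equation}

We first treat $y=1$.
In this case~$F_{n,y}$ is the image of~$f$ under the automorphism $b\mapsto b^{1/p^n}$ of~$\K$.
So if~$e(r)$ is the integer given by Proposition~\ref{p:level}, then~$\Phi_n(f)$ has~$e(r)p^n$ zeros in~$B_r$ for large~$n$.
It has $i_n-i_{n-1}$ zeros in~$\mK$, and $(i_n-i_{n-1})/p^n$ tends to~$e$.
Thus~$e(r)$ is nondecreasing and at most~$e$, so it is equal to a constant~$e'$ for $r\ge r_0$.
For these~$r$ the orbits~$O(\zeta_i)$ do not depend on~$r$, and there is $c>0$ such that
\[ d(\rho(\zeta),1)=c\prod_{i=1}^{e'}\delta(\zeta,\zeta_i)\quad\text{on $\mK$.} \]
Then $M(r)=cr^{e'}$ for $r>r_0$, and~\eqref{eq:slope} forces $c=1$ and $e'=e$.
This proves that~$e$ is an integer, and~\eqref{eq:product} for $y=1$.
The numbers $(i_n-i_{n-1})/p^n$ are integers by Lemma~\ref{l:cycles}, so they are eventually equal to~$e$.
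Consequently,
\begin{equation}
  \label{eq:all}
  \text{for large~$n$, all the zeros of~$\Phi_n(f)$ in~$\mK$ lie in~$B_{r_0}$.}
\end{equation}

Now let~$y$ be arbitrary, and choose $r_0<r_1<r<1$ with $r_1^e>d(y,1)$.
By the case $y=1$, we have $d(\rho(\zeta),y)=|\zeta|^e$ for $|\zeta|>r_1$, and $\sup_{B_t}d(\rho,y)=t^e$ for $t\ge r_1$.
Let $\zeta_1,\ldots,\zeta_{e''}$ be given by Proposition~\ref{p:level} for~$r$ and~$y$.
The first formula in~\eqref{eq:local}, with $\zeta=0$, becomes
\[ t^e=r^{e-e''}\prod_{i=1}^{e''}\max\{t,|\zeta_i|\}\quad\text{for $r_1\le t\le r$.} \]
So exactly~$e$ of the points~$\zeta_i$ lie in~$B_{r_1}$, and the others have norm~$r$.
For the latter, $\delta(\cdot,\zeta_i)$ is equal to~$r$ on~$B_{r_1}$.
The second formula in~\eqref{eq:local} thus gives~\eqref{eq:product} on~$B_{r_1}$.
Outside~$B_{r_1}$, both sides of~\eqref{eq:product} are equal to~$|\zeta|^e$.
\end{proof}

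\begin{proof}[Proof of Theorem~\ref{thm:distribution}]
The two sufficient conditions come from Theorem~\ref{thm:rotation}(3) and Theorem~\ref{thm:uniformization}.
If~$\rho$ is not identically~$1$, then by~\eqref{eq:identity} Proposition~\ref{p:level} applies with $y=1$ to every admissible~$r$.
Part~(1) follows from~\eqref{eq:local} and Theorem~\ref{thm:rotation}(3).
For $y=1$ the points~$\zeta_{i,n}$ are periodic for~$f$.
Replacing each by a point of its cycle closest to~$\zeta_i$, we obtain~(2).
The normalized sum in~(3) is then equal to $\sum_i\int\phi(f^a(\zeta_{i,n}))\dd a$, and~(3) follows by dominated convergence.
The last assertion follows from~\eqref{eq:all} and the equality $e'=e$ above, since each~$\Delta_n$ has finitely many zeros.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:quadratic}]
The reduction $z+z^2$ is $1$-ramified, and~$\Pi_n$ is a single cycle for every $n\ge1$, see~\cite[Theorem~C and \S1.5]{LRL16a}.
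So~$\Pi_n$ is the whole list of zeros of~$\Phi_n(f)$, and Theorem~\ref{thm:distribution} applies with $e=1$.
A parabolic point would be a zero of~$\Phi_n(f)$ for every large~$n$, so there is none, and~$O(\zeta_1)$ is an odometer.
Finally, \eqref{eq:product} gives $|\zeta_1|=\delta(0,\zeta_1)=d(\lambda,1)=|\lambda-1|^{1-1/p}$.
\end{proof}

\section{Linearization}
\label{s:linearization}
In this section we prove Theorem~\ref{thm:linearization} and its corollaries.
When the rotation number is constant equal to~$y$, the series~$F_{n,y}$ are close to having finite order.
We linearize suitable elements of finite order in characteristic zero, and bring the result back to~$\K$.

\begin{proof}[Proof of Theorem~\ref{thm:linearization}]
By Theorem~\ref{thm:rotation}(1) and~(2), we can assume the cycle is the fixed point~$0$, with multiplier $\lambda\neq1$.
If it is linearizable, then there is a univalent~$h$ with $h(\lambda z)=f(h(z))$.
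For the lift~$[\lambda]z$ of~$\lambda z$, every~$\rho_n$ is constant.
So~$\rho_f$ is constant on the disk~$h(\mK)$, and hence on~$\mK$ by~\eqref{eq:identity}.

Conversely, suppose~$\rho_f$ is constant, and therefore equal to $y\=\lambda$.
Let~$F$ be the Teichm{\"u}ller lift, and put $g_n\=F_{n,y}$.
This series fixes~$0$, and its multiplier $\omega_n\=\lambda\lv n$ is a root of unity of order~$p^n$ in~$C_y$.
Note that
\[ |\omega_1-1|_y=|p|_y^{1/(p-1)}=|\lambda-1|^{1/p}. \]
Choose~$r$ so small that $\|\Delta_0\|_r=|\lambda-1|r$, choose~$c$ in~$\K$ with $0<|c|<r$, and put $r_n\=r^{1/p^n}$.
Comparing the coefficients of $g_n^{p^{n-1}}(z)-z$ with those of~$\Delta_{n-1}$ modulo~$p$, and using~\eqref{eq:decay}, we find
\begin{equation}
  \label{eq:free}
  \|g_n^{p^{n-1}}(z)-z\|_{r_n}\le|\omega_1-1|_y\,r_n.
\end{equation}
By~\eqref{eq:distance} and the uniform convergence of~$\rho_n$ to~$y$ on~$B_r$, we have
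\[ \eta_n\=\|g_n^{p^n}(z)-z\|_{r_n}/r_n\to0. \]

Fix $m\ge1$ and let~$n$ be large.
On analytic functions on~$B(0,r_n)$, composition with~$g_n^{p^n}$ is an operator~$1+U$ with $\|U\|\le\eta_n$.
For $|t|_y\le|p|_y^{-m}$ the series $\exp(t\log(1+U))$ converges.
It is the exponential of a derivation, so it is the composition with an automorphism~$\tau_t$ of this disk.
This automorphism commutes with~$g_n$, is tangent to the identity at~$0$, and satisfies $\|\tau_t(z)-z\|_{r_n}\le|t|_y\eta_nr_n$.
Put
\[ \sigma\=g_n^{p^{n-m}}\circ\tau_{-1/p^m}. \]
Then~$\sigma$ commutes with~$g_n$, has multiplier~$\omega_m$ at~$0$, and has order exactly~$p^m$.
For large~$n$, the series $\sigma^{p^{m-1}}(z)-z$ also satisfies the bound~\eqref{eq:free}.
Its linear coefficient is $\omega_1-1$, so it has no zero with $0<|z|_y<r_n$.
Thus the group generated by~$\sigma$ acts freely on this punctured disk.

Let~$R$ be the ring of analytic functions on the closed disk of radius $|c|^{1/p^n}<r_n$ about~$0$.
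The function $x\=\prod_{j=0}^{p^m-1}\sigma^j(z)$ vanishes only at~$0$, to order~$p^m$.
So~$R$ is free of rank~$p^m$ over the ring~$R_0$ of analytic functions of~$x$.
This ring is a principal ideal domain, and it is the ring of invariants of~$\sigma$.
Consider the $R_0$-module
\[ \{\phi\in R:\phi\circ\sigma=\omega_m\phi\}. \]
Applying the projector $\phi\mapsto p^{-m}\sum_j\omega_m^{-j}\phi\circ\sigma^j$ to~$z$, we find in it a function with a simple zero at~$0$.
Applying it to interpolating polynomials, we find a function that is nonzero at any prescribed point different from~$0$.
The quotient of two elements of the module is invariant, so the module is free of rank one.
It follows that a generator~$H$ has a simple zero at~$0$ and no other zero.
Normalize it by $H'(0)=1$, so that $H(c\lv nz)/c\lv n$ has integer coefficients.
Since~$g_n$ commutes with~$\sigma$, the function~$H\circ g_n$ is in~$R_0H$.
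Therefore
\begin{equation}
  \label{eq:jet}
  H\circ g_n\equiv\omega_nH\pmod{z^{p^m+1}}.
\end{equation}

Write $H(c\lv nz)/c\lv n=\sum_{j\ge1}b_{j,n}\lv nz^j$ with~$b_{j,n}$ in~$\cO_{\K}$ and $b_{1,n}=1$.
Put $h_n(z)\=\sum_jb_{j,n}z^j$ and $\widehat f(z)\=f(cz)/c$.
Reducing the rescaled form of~\eqref{eq:jet} modulo~$p$, we see that the coefficients of $h_n\circ\widehat f-\lambda h_n$ of degree at most~$p^m$ have norm at most~$|p|_y^{p^n}$.
This bound tends to~$0$.
Let $h(z)=z+\cdots$ be the formal solution of $h\circ\widehat f=\lambda h$.
Its coefficients solve a triangular linear system with nonzero diagonal entries~$\lambda^j-\lambda$.
So for $j\le p^m$, the coefficient of~$z^j$ in~$h$ is the limit of~$b_{j,n}$ as $n\to+\infty$, and thus lies in~$\cO_{\K}$.
Since~$m$ is arbitrary, $h$ converges on~$\mK$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:contagion}]
If a nonparabolic cycle is linearizable, then~$\rho_f$ is a constant different from~$1$.
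The first assertion thus follows from Theorems~\ref{thm:rotation}(3) and~\ref{thm:linearization}.
If~$e(\widetilde f)$ is finite, then~$\rho_f$ is surjective, so no nonparabolic cycle is linearizable.
A parabolic one is not linearizable either, because no iterate of~$f$ is the identity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:centralizer}]
After a scale change, $f$ is wild.
Fix an admissible~$r$.
By Theorem~\ref{thm:linearization} and~\eqref{eq:identity}, the diameter~$M$ of~$\rho_f(B_r)$ is positive.
For every~$y$ in~$\rho_f(B_r)$ we have $\sup_{B_r}d(\rho_f,y)=M$.
So by Proposition~\ref{p:level}, each level set of~$\rho_f$ in~$B_r$ consists of at most $E\=\lfloor\log M/\log r\rfloor$ orbits.

Let $g_0,\ldots,g_E$ be invertible germs commuting with~$f$.
For small $c\neq0$, the series~$cz$ and~$g_i(cz)$ are univalent, map~$\mK$ into~$B_r$, and semiconjugate $f(cz)/c$ to~$f$.
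By Theorem~\ref{thm:rotation}(1), we have $\rho_f\circ g_i=\rho_f$ on~$c\mK$.
The periodic points are countable, so we can choose a nonperiodic~$\zeta$ in~$c\mK$.
Two of the points~$g_i(\zeta)$ lie in the same orbit, say $g_i(\zeta)=f^a(g_j(\zeta))$ with $i\neq j$.
Then~$g_i$ and~$f^a\circ g_j$ agree on the infinite compact set~$O(\zeta)$, so they are equal.
Hence the index is at most~$E$.

For the last assertion, call the two germs~$f$ and~$g$.
No nontrivial iterate of~$g$ has the form~$f^a$, so~$f$ is linearizable.
Since~$\lambda$ is not a root of unity, every germ commuting with~$\lambda z$ is linear.
\end{proof}

\section{Examples and a question}
\label{s:examples}

\begin{example}
Let~$p$ be odd and $f(z)\=(1+z)^{1+p}-1$, so that $e(\widetilde f)=p-1$.
The same formula defines a lift~$F$, and~$\Phi_n(F)$ is a unit times $\sum_{j=0}^{p-1}(1+z)^{jp^n}$.
Since $(1+[\zeta^{1/p^n}])^{p^n}$ tends to~$[1+\zeta]$, we obtain
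\[ \rho_f(\zeta)=(1+\zeta)^p. \]
The $p-1$ orbits in a level set correspond to the cosets of~$1+p\Z_p$ in~$\Z_p^\times$.
Theorem~\ref{thm:uniformization} says that this picture persists for series that have no relation to a group.
\end{example}

\begin{example}
Let $1\le q\le p-3$ and $0<|a|<1=|b|$, and consider $f(z)\=z(1+az^q+bz^{q+1})$.
By~\cite[Example~3]{NRL20}, the series~$f$ is $q$-ramified, its reduction is $(q+1)$-ramified, and all its periodic points in~$\mK$ that are not fixed lie on the sphere of radius $|a|\cdot|\resit(f)|^{1/p}$.
The series~$\Phi_n(f)$ has $(q+1)p^n$ zeros, of which~$qp^n$ are at the origin.
The other fixed point $-a/b$ is not parabolic, so it is not a zero.
Thus~$q$ of the points~$\zeta_i$ in Theorem~\ref{thm:distribution} are equal to~$0$, and the last one lies on the sphere.
So on this sphere the cycles can only accumulate on the single orbit~$O(\zeta_{q+1})$.
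\end{example}

Our results give no information on the periodic points when~$\rho_f$ is identically~$1$.
In that case every cycle is parabolic, and by~\eqref{eq:height} the numbers $\|f^{p^n}(z)-z\|_r^{1/p^n}$ tend to~$0$.
An example is $z+z^p$.

\begin{question}
Does the space of orbits of a wild power series of infinite order with $\rho_f\equiv1$ admit a description similar to that of Theorem~\ref{thm:uniformization}?
\end{question}

\end{document}
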